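\documentclass[10pt,reqno]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\LL}{\mathbb L}
\newcommand{\al}{\alpha}
\newcommand{\bt}{\beta}
\newcommand{\la}{\lambda}
\newcommand{\ka}{\kappa}
\newcommand{\ep}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\kk}{\mathbf k}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Wr}{\operatorname{Wr}}
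\newcommand{\adj}{\operatorname{adj}}
\newcommand{\wto}{\rightharpoonup}

\title{The sharp Sobolev threshold for the stability of Gardner breathers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that breathers of the focusing Gardner equation are orbitally stable in $H^s(\R)$ if and only if $s\ge-\frac12$. The parameters of the breather and the quadratic coefficient of the equation are arbitrary. The same holds for all superpositions of solitons and breathers with distinct spectral parameters. The proof combines $(i)$ conservation laws that are coercive at the critical regularity and $(ii)$ Lipschitz bounds for the Darboux transformation. Below the threshold, norm inflation occurs at every breather.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Preliminaries}
We study real solutions of the focusing Gardner equation
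\begin{equation}\label{GE}
w_t+(w_{xx}+3\mu w^2+w^3)_x=0,\qquad (t,x)\in\R^2,\quad \mu\in\R .
\end{equation}
For $\mu=0$ this is the modified Korteweg--de Vries equation (mKdV). For general $\mu$, the function $w+\mu$ solves mKdV in a moving frame, with limit $\mu$ at infinity. The scaling
\begin{equation}\label{scal}
w_L(t,x)=L^{-1}w(L^{-3}t,L^{-1}x),\qquad \mu_L=\mu/L,
\end{equation}
preserves this family of equations and the $\dot H^{-1/2}$ norm, so we call $s=-\frac12$ the critical regularity.

Data in $H^\infty=\bigcap_kH^k(\R)$ generate unique global solutions in $C^\infty(\R;H^\infty)$ \cite{Ka,A1}, which we call \emph{smooth solutions}. Alejo \cite{A1} proved local well-posedness of \eqref{GE} in $H^s$ for $s>\frac14$. For $\mu=0$, Harrop-Griffiths, Killip and Vi\c san \cite{HKV} proved global well-posedness for $s>-\frac12$.

\subsection{Breathers and their stability}
Breathers of \eqref{GE} go back to Pelinovsky and Grimshaw \cite{PG}; see also \cite{Sl,A2}. We use the following normalization.

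\begin{defn}[Gardner breather]\label{defB}
Let $\al,\bt>0$, $\mu,x_1,x_2\in\R$ and $\Delta=\al^2+\bt^2-2\mu^2$. Set
\[
y_1=x+(\al^2-3\bt^2)t+x_1,\qquad y_2=x+(3\al^2-\bt^2)t+x_2,
\]
\[
F+iG=e^{-\bt y_2}+(\Delta-2\sqrt2\,i\mu\bt)e^{\bt y_2}-\frac{2\bt}{\al}\Big[(\sqrt2\mu+i\bt)\sin\al y_1+i\al\cos\al y_1\Big],
\]
with $F,G$ real. The breather is $B_{\al,\bt,\mu}(t,x;x_1,x_2)=2\sqrt2\,\partial_x\arg(F+iG)$.
\end{defn}

\begin{rem}
If $\Delta>0$, subtracting $(\log\Delta)/2\bt$ from $y_2$ and adding $\pi-\arctan(\al/\bt)$ to $\al y_1$ gives the formula of \cite{A2}. The condition $\Delta>0$ imposed there is not needed: by Lemma \ref{Darboux}, $B_{\al,\bt,\mu}$ is a smooth real solution for every $\mu$.
\end{rem}

Breathers belong to a larger family. Call $\kk=(\ka_1,\dots,\ka_n)$ \emph{admissible} if the $\ka_j$ are distinct, $\re\ka_j>0$, and for each $j$ there is $j^*$ with $\ka_{j^*}=\bar\ka_j$. Call $c\in\C^n$ \emph{symmetric} if $c_{j^*}=\bar c_j$. Products and exponentials of such vectors are taken entrywise.

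\begin{defn}[Multi-breather]\label{defM}
Let $\kk$ be admissible and let $c$ be symmetric with nonzero entries. With $m=\mu/\sqrt2$, set
\[
z_j=\ka_jx-4\ka_j^3t,\qquad p_j=e^{-z_j}+c_j(m+i\ka_j)e^{z_j},\qquad \tau=\Wr(p_1,\dots,p_n),
\]
where $\Wr$ is the Wronskian in $x$. The multi-breather is $B_{\kk,c}=2\sqrt2\,\partial_x\arg\tau$. Its \emph{orbit} is the set of profiles $B_{\kk,ce^a}(0,\cdot)$ with $a$ symmetric.
\end{defn}

Each real $\ka_j$ contributes a soliton and each conjugate pair a breather. Definition \ref{defB} is the case $n=2$, $2\ka_1=\bt+i\al$, $c_1=2e^{\bt x_2+i\al x_1}$, in which $\tau$ is a constant multiple of $F+iG$. We say that $B$ is \emph{orbitally stable in $H^s$} if, for each $\ep>0$, every smooth solution that starts close enough to $B(0)$ in $H^s$ stays within $H^s$ distance $\ep$ of the orbit for all time.

Alejo \cite{A2} proved that Gardner breathers are orbitally stable in $H^2$ when $0<\mu<\sqrt{(\al^2+\bt^2)/2}$. His proof uses a Lyapunov functional defined on $H^2$, as in the work of Alejo and Mu\~noz \cite{AM1} on mKdV. The method was later applied to the fifth order Gardner equation \cite{AK} and to sums of mKdV solitons and breathers \cite{Se}.

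More is known when $\mu=0$. Alejo and Mu\~noz \cite{AM2} reached $H^1$ by B\"acklund transformations. Koch and Tataru \cite{KT2} proved that all multisolitons of mKdV and of the cubic Schr\"odinger equation, breathers included, are stable in $H^s$ for $s>-\frac12$. Their theorem concerns the zero background and leaves out the critical exponent. For KdV multisolitons in $H^{-1}$, see Killip and Vi\c san \cite{KV}. We know of no earlier stability theorem for breathers below $H^2$ when $\mu\ne0$, and of none in $H^{-1/2}$ for any $\mu$.

\subsection{Main results}
We determine the exact range of Sobolev spaces in which stability holds.

\begin{thm}\label{main}
Let $\mu,s\in\R$. Every Gardner breather, and more generally every multi-breather, is orbitally stable in $H^s(\R)$ if and only if $s\ge-\frac12$.
\end{thm}

The precise statements are Theorems \ref{stab} and \ref{inst}. A perturbation that is small in $H^{-1/2}$ remains, up to modulation of the shifts, bounded by a constant times its initial size in \emph{every} $H^s$ with $s\ge-\frac12$. The constants do not depend on the positions of the components, and their velocities may coincide. The result applies to all $H^s$ data, since we also construct the flow in this range (Theorem \ref{WP}). We do not treat repeated spectral parameters, such as the double pole solution.

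\begin{rem}
The endpoint relies on the reality of $w$. For the cubic Schr\"odinger equation and complex mKdV, norm inflation occurs at the origin of $H^{-1/2}$; see \cite{HKV}. For real focusing mKdV, \cite{HKV} exhibits a weaker phenomenon: bounded subsets of $H^{-1/2}$ need not stay bounded. This is compatible with our estimates, which concern compact sets or small neighborhoods.
\end{rem}

The overall scheme is to remove the coherent structure, use the stability of zero, and put the structure back. It comes from Merle and Vega \cite{MV}, Mizumachi and Pelinovsky \cite{MP}, and \cite{AM2,KT2}. Integrating a family of conserved quantities in the spectral parameter is an idea of \cite{KT1,KVZ}.

To carry out this scheme at critical regularity and on a nonzero background, we use that a real potential enters the Lax operator as the generator of a rotation. The Pr\"ufer angle $\vt$ of a Jost solution is then small in $H^{1/2}$. Although it is not controlled in $L^\infty$, the conserved quantity $\int(1-\cos\vt)$ is coercive. The same rotation gives Lipschitz bounds for the Darboux transformation.

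The shifts are controlled through the transfer matrix of the Lax pair, which is entire in the spectral parameter. This matrix also yields uniqueness of the flow, by a Phragm\'en--Lindel\"of argument modeled on Bennewitz's proof of the Borg--Marchenko theorem \cite{Be}. Entire transfer matrices also appear in Kotani's approach to the KdV flow; see \cite{KKZ}. Instability comes from the splitting of a concentrated soliton--antisoliton pair, a mechanism used in \cite{HKV}.

\subsection{Organization of this paper}
Section \ref{S2} contains the conservation laws, and Section \ref{S3} the study of the transfer matrix and of the flow. In Section \ref{S4} we describe multi-breathers as Darboux transforms of zero. Section \ref{S5} treats the Lax operator near a multi-breather. Theorem \ref{main} is proved in Section \ref{S6}. Two algebraic arguments are deferred to the appendices.

\section{Nonlinear identities and conservation laws}\label{S2}

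We put $w=\sqrt2q$ and $\mu=\sqrt2m$, so that \eqref{GE} becomes
\begin{equation}\label{G}
q_t+(q_{xx}+6mq^2+2q^3)_x=0 .
\end{equation}
The scaling \eqref{scal} maps multi-breathers to multi-breathers, so we assume $|m|\le\frac12$. In Sections \ref{S2} and \ref{S3}, all constants are uniform in such $m$. We write $\|\cdot\|_p$ for the $L^p(\R)$ norm, and all potentials are real.

Let $\sigma=\left(\begin{smallmatrix}1&0\\0&-1\end{smallmatrix}\right)$, $J=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$ and $u=m+q$. The Lax pair is
\begin{equation}\label{Lax}
\begin{gathered}
\psi_x=U\psi,\qquad \psi_t=V\psi,\\
U[q]=\la\sigma+uJ,\qquad V[q]=-(4\la^2+2u^2-6m^2)U[q]-2\la u_x\sigma J-u_{xx}J.
\end{gathered}
\end{equation}
Indeed, $U_t-V_x+[U,V]$ equals $J$ times the left side of \eqref{G}. With $U_0=U[0]$ and $\ka^2=\la^2-m^2$, we have $U_0^2=\ka^2I$ and $V[0]=-4\ka^2U_0$.

We will repeatedly use a change of gauge. Let $f=(1+\partial_x)^{-1}z$, so that $\|f\|_{H^{1/2}}=\|z\|_{H^{-1/2}}$. Since $\sigma e^{fJ}=e^{-fJ}\sigma$, the equation $\psi_x=U[p+z]\psi$ is equivalent to
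\begin{equation}\label{gauge}
\chi_x=(U[p]+E)\chi,\qquad \chi=e^{-fJ}\psi,\qquad E=\la(e^{-2fJ}-I)\sigma+fJ .
\end{equation}
The matrix $e^{fJ}$ is a rotation, $E$ is traceless, and $|E|\lesssim(1+|\la|)|f|$.

Let $\Sigma=\{\ka\in\C:\ |\ka|\ge1,\ |\re\ka|\ge|\ka|/12\}$ and $R_\ka=(\ka+\frac12\partial_x)^{-1}$.

\begin{lem}\label{angle}
There is $\delta>0$ such that, if $\eta=\|q\|_{H^{-1/2}}\le\delta$ and $\ka\in\Sigma$, the equation
\begin{equation}\label{Pr}
\tfrac12\vt_x+\ka\sin\vt-m(1-\cos\vt)=q
\end{equation}
has a solution $\vt=\vt_\ka[q]$, real for real $\ka$, with the following properties.
\begin{enumerate}
\item $|\ka|^{1/2}\|\vt\|_2+\|\vt\|_{\dot H^{1/2}}+\|\vt-R_{|\ka|}q\|_\infty\lesssim\eta$, and $\|\vt\|_2\approx\|R_\ka q\|_2$.
\item The function $b=b_\ka[q]=\frac12\vt-(1+\partial_x)^{-1}q$ satisfies $\|b\|_{H^1}\lesssim|\ka|^{1/2}\eta$ and $\|\im b\|_\infty\lesssim\eta$.
\item The map $q\mapsto\vt$ is Lipschitz from this ball to $H^{1/2}$. If $q_\nu\wto q$ weakly in the ball, then $\vt_\nu\to\vt$ in $L^2_{loc}$ and $b_\nu\to b$ locally uniformly.
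\item If $q(t)$ is a smooth curve in $H^\infty$, so is $\vt(t)$.
\end{enumerate}
\end{lem}

\begin{proof}
Write \eqref{Pr} as
\[
\vt=R_\ka q+R_\ka\cN(\vt),\qquad \cN(\vt)=\ka(\vt-\sin\vt)+m(1-\cos\vt),
\]
and let $\|\vt\|_*=|\ka|^{1/2}\|\vt\|_2+\|\vt\|_{\dot H^{1/2}}+\|\im\vt\|_\infty$. The symbol of $R_\ka$ has modulus comparable to $(|\ka|+|\xi|)^{-1}$. That of $R_\ka-R_{|\ka|}$ is $O(|\ka|(|\ka|+|\xi|)^{-2})$. Since $R_{|\ka|}q$ is real, Plancherel and Cauchy--Schwarz give
\[
\|R_\ka q\|_*+\|(R_\ka-R_{|\ka|})q\|_\infty\lesssim\eta,\qquad \|R_\ka g\|_*+\|R_\ka g\|_\infty\lesssim|\ka|^{-1/2}\|g\|_2
\]
for complex $g\in L^2$. In the strip $|\im\vt|\le1$ we have $|\cN'(\vt)|\lesssim|\ka||\vt|$. Moreover,
\begin{equation}\label{GN}
\|\vt\|_4^2\lesssim\|\vt\|_2\|\vt\|_{\dot H^{1/2}}\le|\ka|^{-1/2}\|\vt\|_*^2 .
\end{equation}
Therefore
\[
\|R_\ka(\cN(\vt_1)-\cN(\vt_2))\|_*\lesssim(\|\vt_1\|_*+\|\vt_2\|_*)\|\vt_1-\vt_2\|_* .
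\]
The contraction principle gives a unique solution in a fixed small ball of $\|\cdot\|_*$. It is Lipschitz in $q$ and satisfies $\|\vt\|_*\lesssim\eta$. Also $\|R_\ka\cN(\vt)\|_\infty\lesssim\eta^2$ and $\|R_\ka\cN(\vt)\|_2\lesssim\eta\|\vt\|_2$. This proves (1).

Item (2) follows from $b_x=(1+\partial_x)^{-1}q-\ka\sin\vt+m(1-\cos\vt)$. For (3), use Rellich's theorem: any weak limit of $\vt_\nu$ solves \eqref{Pr} and lies in the ball of uniqueness.

For (4), the equation gives regularity in $x$, and continuity in $t$ with values in $H^1$. The linearization $\frac12\partial_x+\ka\cos\vt-m\sin\vt$ is invertible from $H^1$ to $L^2$, since its coefficient tends to $\ka$ at both ends and $\re\ka\neq0$. The implicit function theorem and the equation give smoothness in $t$.
\end{proof}

\begin{lem}\label{Jost}
Let $q$ be a smooth solution with $\|q(t)\|_{H^{-1/2}}\le\delta$ on a time interval. Let $\ka\in\Sigma$, $\la^2=\ka^2+m^2$ and $\vt=\vt_\ka[q]$. Choose $\theta_0$ with $\la\cos\theta_0=\ka$, $\la\sin\theta_0=m$, and $y$ with $y_x=q$, $y_t=-(q_{xx}+6mq^2+2q^3)$. Then
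\[
\psi=e^he^{(\theta_0+\vt)J/2}\binom10,\qquad
h=\ka x-4\ka^3t-\frac{\la^2}{\ka}\int_{-\infty}^x(1-\cos\vt)-\frac m\ka\Big(y-\frac\vt2\Big),
\]
solves \eqref{Lax}, and $\cA_\ka[q]=\int_\R(1-\cos\vt)$ is conserved.
\end{lem}

\begin{proof}
With $\theta=\theta_0+\vt$, the equation $\psi_x=U\psi$ reads
\[
\tfrac12\theta_x=u-\la\sin\theta,\qquad h_x=\la\cos\theta=\ka\cos\vt-m\sin\vt .
\]
The first identity is \eqref{Pr}. The second follows by using \eqref{Pr} to eliminate $\sin\vt$.

By compatibility, $\rho=\psi_t-V\psi$ also solves $\rho_x=U\rho$, and $|\rho|\lesssim|\psi|$ at each time. The determinant $\det(\psi,\rho)$ is constant in $x$, and $\psi$ decays at one end because $h_x\to\ka$. Hence $\rho=C(t)\psi$.

As $x\to\pm\infty$, the direction of $\psi$ tends to the eigenline of $U_0$ with eigenvalue $\ka$, and $V\to-4\ka^2U_0$. So $C(t)$ is the limit of $h_t+4\ka^3$ at either end. This limit is $0$ at $-\infty$ and $-\frac{\la^2}\ka\frac d{dt}\cA_\ka$ at $+\infty$.
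\end{proof}

For real $\ka\ge1$ and integers $N\ge0$, set
\[
\|q\|_{N,\ka}^2=\int\frac{(1+\xi^2)^N}{\ka^2+\xi^2}|\hat q(\xi)|^2d\xi .
\]
By \eqref{GN}, $|\cA_\ka-\frac12\|\vt\|_2^2|\lesssim\|\vt\|_4^4\lesssim\eta^2\|\vt\|_2^2$. After decreasing $\delta$, we get
\begin{equation}\label{coer}
\cA_\ka[q]\approx\|q\|_{0,\ka}^2\qquad\text{uniformly for }\ka\ge1,\ \|q\|_{H^{-1/2}}\le\delta .
\end{equation}
The higher order version is proved in Appendix \ref{AppA}.

\begin{lem}\label{high}
For each $N\ge1$ there are $\delta_N>0$ and functionals $\mathcal E_{N,\ka}$, $\ka\ge1$, on $\{q\in H^\infty:\|q\|_{H^{N-1}}\le\delta_N\}$ such that $\mathcal E_{N,\ka}[q]\approx\|q\|^2_{N,\ka}$ uniformly in $\ka$. They are conserved by smooth solutions as long as these remain in this set.
\end{lem}

\begin{prop}\label{zero}
There is $\delta_0>0$ such that smooth solutions with $\|q(0)\|_{H^{-1/2}}\le\delta_0$ satisfy
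\begin{equation}\label{apriori}
\sup_t\|q(t)\|_{H^s}\le C_s\|q(0)\|_{H^s}\qquad\text{for all }s\ge-\tfrac12 .
\end{equation}
If the data range over a precompact subset of a small enough ball of $H^s$, then $\int_{|\xi|\ge K}(1+\xi^2)^s|\hat q(t)|^2\to0$ as $K\to\infty$, uniformly in $t$ and in the data.
\end{prop}

\begin{proof}
Let $N=\lfloor s\rfloor+1$, and first suppose that $q(0)$ is small in $H^s$. As long as $q$ stays small in $H^{\max(N-1,-1/2)}$, \eqref{coer} and Lemma \ref{high} give $\|q(t)\|_{N,\ka}\lesssim\|q(0)\|_{N,\ka}$. Consequently, for $K\ge1$,
\begin{equation}\label{tails}
\int\frac{(1+\xi^2)^N}{(K^2+\xi^2)^{N-s}}|\hat q(t)|^2d\xi\lesssim\int\frac{(1+\xi^2)^N}{(K^2+\xi^2)^{N-s}}|\hat q(0)|^2d\xi .
\end{equation}
To see this, take $\ka=K$ if $s=N-1$, and otherwise integrate the squared inequality against $\ka^{2(s-N)+1}d\ka$ over $[K,\infty)$. The case $K=1$ and a continuity argument give \eqref{apriori}, so \eqref{tails} holds for all time. Letting $K\to\infty$ gives the last assertion.

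If $s<0$, we only used smallness in $H^{-1/2}$. Now let $s\ge0$ and $M=\|q(0)\|_{H^s}$. For $\delta_0\le1$, interpolation gives $\|q(0)\|_2\le\min(M,M^{1/(2s+1)})$. Apply \eqref{scal} with $L=C(1+M^{2/(2s+1)})$ and $C$ large. Then
\[
\|q_L(0)\|_{H^s}\lesssim L^{-1/2}\|q(0)\|_2+L^{-s-1/2}M
\]
is small. Applying the first case to $q_L$ and scaling back, we get $\|q(t)\|_{\dot H^s}\lesssim L^s\|q(0)\|_2+M\lesssim M$. Since the $L^2$ norm is conserved, \eqref{apriori} follows.
\end{proof}

\section{The Gardner flow at critical regularity}\label{S3}

Let $q$ be a smooth solution with $\eta=\sup_t\|q(t)\|_{H^{-1/2}}$ small, and let $f=(1+\partial_x)^{-1}q$. Let $\Psi$ be the fundamental matrix of \eqref{Lax} with $\Psi(0,0)=I$. The \emph{transfer matrix} is
\[
T(t,x,\la)=e^{-f(t,x)J}\,\Psi(t,x,\la)\,e^{f(0,0)J}.
\]
It has determinant one. It is entire in $\la$ and bounded by $Ce^{C|\la|^3}$, with $C$ depending on $q,t,x$. For $q=0$ it equals $T_0=e^{(x-4\ka^2t)U_0}$. Put
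\[
\Omega=\{|\la|<2\}\cup\{|\re\la|<|\la|\sin\tfrac\pi{20}\}.
\]
On the unbounded part of $\overline\Omega$ we have $\re\la^4\gtrsim|\la|^4$ and $\re\la^8\gtrsim|\la|^8$. For $\la\notin\Omega$ we take $\ka=\la(1-m^2/\la^2)^{1/2}$. Then $|\ka-\la|\le|\la|/16$, so $\pm\ka\in\Sigma$.

\begin{lem}\label{transfer}
Let $|t|\le1$ and $|x|\le r$. The following hold with constants depending only on $r$.
\begin{enumerate}
\item For $\la\notin\Omega$ we have $T=P(t,x)H(t,x)P(0,0)^{-1}$. Here $H$ is diagonal, $H=\exp\big((\ka x-4\ka^3t)\sigma+O(\eta)\big)$, and $P^{\pm1}=O(1)$. For fixed $\la$, $P(t,x)$ is a continuous function of the two numbers $b_{\pm\ka}[q(t)](x)$.
\item For all $\la\in\C$ we have $|T-T_0|\le C\eta\,e^{C|\la|^4}$.
\end{enumerate}
\end{lem}

\begin{proof}
Apply Lemma \ref{Jost} to $\pm\ka$, with $\theta_0^+=\arcsin(m/\la)$ and $\theta_0^-=\pi-\theta_0^+$. This gives the factorization, where $P$ has columns $e^{(\theta_0^\pm/2+b_{\pm\ka})J}\binom10$ and $H$ has entries $\exp(h_\pm(t,x)-h_\pm(0,0))$.

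By Lemma \ref{angle}, $\im b_{\pm\ka}$ and $b_\ka-b_{-\ka}$ are $O(\eta)$. So $P$ is bounded and $|\det P|=|\cos(\theta_0^++b_\ka-b_{-\ka})|\gtrsim1$. Also $P=P_0+O(\eta|\la|)$, where $P_0$ corresponds to $q=0$ and $P_0\sigma P_0^{-1}=U_0/\ka$.

Next, $|\la^2/\ka|\int|1-\cos\vt|\lesssim\eta^2$ and $b/\ka=O(\eta)$. Since $y-\vt/2=(y-f)-b$ and $(y-f)_x=f$, we obtain
\[
H=\exp\big((\ka x-4\ka^3t-Y(t)/\ka)\sigma+O(\eta)\big),\qquad Y(t)=m\big[(y-f)(t,0)-(y-f)(0,0)\big].
\]

We claim that $|Y(t)|\lesssim\eta$. Since $Y$ is continuous and $Y(0)=0$, it suffices to prove this assuming $|Y(t)|\le1$. Under this assumption,
\[
T(t,0,\la)\,e^{4\ka^2tU_0}=e^{-YU_0/\ka^2}+O(\eta e^{C|\la|^3})\qquad\text{on }\partial\Omega .
\]
Multiply by $\frac12\sigma e^{-\ka^4}$, take the trace, and integrate over $\partial\Omega$. The left side is entire of order at most three, so it contributes zero. The error contributes $O(\eta)$. In the main term we deform the contour to $|\la|=2$ and substitute $z=\ka^2$, obtaining
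\[
O(\eta)=\oint_{|\la|=2}\frac\la\ka\sinh\Big(\frac Y\ka\Big)e^{-\ka^4}d\la=2\pi i\sum_{j\ge0}\frac{(-1)^jY^{4j+1}}{j!\,(4j+1)!}.
\]
The right side has modulus at least $\pi|Y|$. This proves the claim and (1).

By (1), $T-T_0=O(\eta e^{C|\la|^3})$ outside $\Omega$. The function $(T-T_0)e^{-\la^4}$ is thus $O(\eta)$ on $\partial\Omega$, and it tends to zero at infinity in $\overline\Omega$. The maximum principle gives (2).
\end{proof}

\begin{lem}\label{weak}
Let $q^1_\nu,q^2_\nu$ be smooth solutions, uniformly small in $L^\infty_tH^{-1/2}$, and let $|t_\nu|\le1$. Suppose that $q^1_\nu(0)$ and $q^2_\nu(0)$ have the same weak limit, and that $q^i_\nu(t_\nu)\wto p^i$ for $i=1,2$. Then $p^1=p^2$.
\end{lem}

\begin{proof}
Let $S_\nu(x,\la)=T^1_\nu(t_\nu,x,\la)T^2_\nu(t_\nu,x,\la)^{-1}$ and $f^i=(1+\partial_x)^{-1}p^i$. By Lemma \ref{transfer}(2) and Montel's theorem, $S_\nu(0,\cdot)$ converges along a subsequence. The coefficients in \eqref{gauge} converge in $L^2_{loc}$. Hence $S_\nu(x,\la)\to S(x,\la)$ for all $x$ and $\la$, where
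\begin{equation}\label{Seq}
S_x=A^1S-SA^2,\qquad A^i=\la e^{-2f^iJ}\sigma+(m+f^i)J .
\end{equation}
For each $x$, the function $S(x,\cdot)$ is entire and $O(e^{C|\la|^4})$.

Fix $\la\notin\Omega$. By Lemma \ref{angle}(3), $P^1_\nu(0,0)^{-1}P^2_\nu(0,0)\to I$. The factors $H^i_\nu$ and their inverses are bounded in $\nu$, and $H^1_\nu(H^2_\nu)^{-1}$ is bounded independently of $\la$. So $S(x,\cdot)$ is bounded outside $\Omega$. Applying the maximum principle to $Se^{-\ep\la^8}$ in $\Omega$ and letting $\ep\to0$, we find that it is bounded everywhere. Thus $S$ does not depend on $\la$.

At $\la=0$ all transfer matrices are rotations. So $S=e^{gJ}$ with $g$ real, and $g_x=f^1-f^2$ by \eqref{Seq}. The coefficient of $\la$ in \eqref{Seq} gives $e^{-2f^1J}\sigma e^{gJ}=e^{gJ}e^{-2f^2J}\sigma$. This means that $\Theta=f^1-f^2+g$ takes values in $\pi\mathbb Z$ almost everywhere.

Since $\Theta\in H^{1/2}_{loc}$, it is constant (see \cite{BBM}). Indeed, on a bounded interval $I$,
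\[
\int_0^1\int_I|\Theta(x+h)-\Theta(x)|\,dx\,\frac{dh}{h^2}\le\int_0^1\int_I|\Theta(x+h)-\Theta(x)|^2dx\,\frac{dh}{h^2}<\infty,
\]
so the difference quotients tend to zero in $L^1(I)$ along a sequence. Hence $p^1-p^2=\Theta_x=0$.
\end{proof}

\begin{thm}\label{WP}
For $s\ge-\frac12$, the solution map of \eqref{GE} extends uniquely from $H^\infty$ to a continuous map $H^s\to C(\R;H^s)$, the target having the topology of locally uniform convergence.
\end{thm}

\begin{proof}
It suffices to show that smooth solutions with $q_\nu(0)\to q_0$ in $H^s$ form a Cauchy sequence. Continuity of the extension then follows by a diagonal argument. Under \eqref{scal},
\[
\|q_L(0)\|_{H^s}^2=\int L^{-1}(1+\xi^2/L^2)^s|\hat q(0)|^2d\xi .
\]
By dominated convergence this tends to zero as $L\to\infty$, uniformly on compact subsets of $H^s$, even for $s=-\frac12$. So we may assume that the data are small. Smallness persists by Proposition \ref{zero}, and it is enough to work on $[-1,1]$ and iterate.

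Let $|t_\nu|\le1$, and pass to a subsequence with $q_\nu(t_\nu)\wto p$. We claim that the convergence is strong. Take smooth solutions $r_\nu$ with $r_\nu(t_\nu)\to p$ in $H^{-1/2}$. Lemma \ref{weak}, with the origin of time at $t_\nu$, gives $r_\nu(0)\wto q_0$. By Lemma \ref{angle}(3) and Fatou's lemma, $\cA_1$ is continuous and weakly lower semicontinuous. Its conservation gives
\[
\cA_1[q_0]\le\liminf\cA_1[r_\nu(0)]=\cA_1[p]\le\liminf\cA_1[q_\nu(t_\nu)]=\cA_1[q_0].
\]
Hence $\cA_1[q_\nu(t_\nu)]\to\cA_1[p]$.

Let $\vt_\nu$ and $\vt$ be the corresponding angles for $\ka=1$. Along a subsequence, $d_\nu=\vt_\nu-\vt\to0$ almost everywhere, and
\[
0\le1-\cos d_\nu\le2(1-\cos\vt_\nu)+2(1-\cos\vt).
\]
Generalized dominated convergence gives $\int(1-\cos d_\nu)\to0$. Since $d_\nu$ is small in $H^{1/2}$, \eqref{GN} gives $\|d_\nu\|_2\to0$. By \eqref{Pr}, $q_\nu(t_\nu)\to p$ in $H^{-1}$. The last assertion of Proposition \ref{zero} upgrades this to $H^s$, proving the claim.

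If the sequence were not Cauchy, two subsequences would stay a fixed distance apart at some times $t_\nu$. After extraction both converge strongly at these times, and the limits agree by Lemma \ref{weak}. This is a contradiction.
\end{proof}

\section{Darboux characterization of Gardner breathers}\label{S4}

Fix an admissible $\kk$ and a small compact convex neighborhood $\cK$ of it among the symmetric vectors. From now on, constants may depend on $m$, $\cK$ and the Sobolev index, but never on $c$ or $t$.

Let $\la_j=(\ka_j^2+m^2)^{1/2}$, with $\re\la_j>0$. Let $\LL$ be the compact manifold of tuples $\ell=(\ell_1,\dots,\ell_n)$ of complex lines in $\C^2$ with $\ell_{j^*}=\bar\ell_j$. We write $\dist$ for the angle between two lines, and for the largest such angle between two tuples. A map $\ell(x)\in\LL$ is \emph{parallel} for $q$ if each $\ell_j$ is spanned by a solution of $\psi_x=U[q]\psi$ at $\la=\la_j$. For a map $\ell(t,x)$ we require both equations in \eqref{Lax}.

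The vectors
\[
e^-(\ka)=\binom{-m}{\la+\ka},\qquad e^+(\ka)=-\la\binom{\la+\ka}{-m}
\]
satisfy $U_0e^\pm=\pm\ka e^\pm$. Therefore the lines
\[
\ell_j^c=\C\big(e^-(\ka_j)+\zeta_je^+(\ka_j)\big),\qquad \zeta_j=c_je^{2\ka_jx-8\ka_j^3t},
\]
are parallel for $q=0$. The \emph{center} $X_j(t)$ is the point where $|\zeta_j|=1$. We write $Q_{\kk,c}=B_{\kk,c}/\sqrt2$.

The next lemma is the classical Darboux construction (see \cite{MS,Sl}) in the form we need. It is proved in Appendix \ref{AppB}.

\begin{lem}\label{Darboux}
There are a real matrix polynomial $\cD(\la;\ell)$, a real number $\Phi(\ell)$ and a point $\iota(\ell)\in\LL$, all smooth in $(\kk,\ell)$, with the following properties.
\begin{enumerate}
\item $\det\cD=(-1)^n\prod_j(\la^2-\la_j^2)$, and $\cD(\la_j)$ has kernel $\ell_j$ and range $\iota(\ell)_j$.
\item Let $\ell$ be parallel for $q$, and put $\tilde q=(-1)^nq+\Phi(\ell)$. Then $\cD$ maps solutions of the linear system for $q$ to solutions of that for $\tilde q$, and $\iota(\ell)$ is parallel for $\tilde q$. If $q$ solves \eqref{G} and $\ell$ is parallel in $(t,x)$, then $\tilde q$ solves \eqref{G}.
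\item The transformation $(q,\ell)\mapsto(\tilde q,\iota(\ell))$ is an involution.
\item $\Phi(\ell)=0$ if each $\ell_j$ is an eigenline of $U_0$ at $\la_j$.
\item The Wronskian $\tau$ never vanishes, and $Q_{\kk,c}=\Phi(\ell^c)$.
\end{enumerate}
\end{lem}

\begin{lem}\label{family}
For all $k\ge0$, $\kk\in\cK$ and symmetric $a$,
\[
\|Q_{\kk,c}(t)\|_{H^k}\lesssim1,\qquad \|Q_{\kk,ce^a}(t)-Q_{\kk,c}(t)\|_{H^k}\lesssim|a| .
\]
Suppose that, at time $t$, the functions $\zeta_j$ associated with $(\kk,c)$ and with $(\kk',c')$ agree at $X_j(t)$ for each $j$. Then $\|Q_{\kk',c'}(t)-Q_{\kk,c}(t)\|_{H^k}\lesssim|\kk'-\kk|$.
\end{lem}

\begin{proof}
View $\zeta_j$ as a point of the Riemann sphere. Since $\partial_x\zeta_j=2\ka_j\zeta_j$, we have $\partial_x^kQ_{\kk,c}=\Phi_k(\kk,\zeta)$ with $\Phi_k$ smooth on a compact set. By Lemma \ref{Darboux}(4), $\Phi_k$ vanishes when all $\zeta_j\in\{0,\infty\}$, for every $\kk$. Hence, for some $\gamma>0$,
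\[
|\Phi_k|+|\partial_\kk\Phi_k|\lesssim\sum_je^{-\gamma|x-X_j|}.
\]
If $X_j$ and $\zeta_j(X_j)$ are fixed, the derivative of $\zeta_j$ in $\ka_j$ has spherical length $O(e^{-\gamma|x-X_j|})$. So does its derivative in $\log c_j$. Integrating along segments in the parameters gives the estimates.
\end{proof}

\begin{lem}\label{Lip}
Let $p$ be zero or one of the profiles $Q_{\kk,c}(t)$, and let $z\in H^\infty$ with $\|z\|_{H^{-1/2}}\le1$. If $\ell^0$ is parallel for $p$ and $\ell$ is parallel for $p+z$, then
\[
\|\Phi(\ell)-\Phi(\ell^0)\|_{H^s}\lesssim\|\dist(\ell,\ell^0)\|_2+\|z\|_{H^s}\qquad\text{for all }s\ge-\tfrac12 .
\]
\end{lem}

\begin{proof}
The $L^2$ norm of the difference is bounded by the first term, which settles $s\le0$. For $s>0$, let $k=\lfloor s\rfloor$. A map parallel for $q$ solves $\ell_x=W_0(\ell)+qW_1(\ell)$, where $W_0,W_1$ are smooth vector fields on $\LL$. Hence
\[
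\partial_x^{k+1}\Phi(\ell)=\sum_M\Phi_M(\ell)M(q),
\]
where the $\Phi_M$ are smooth and $M(q)=\prod_{i=1}^d\partial^{k_i}q$ runs over the monomials with $d\ge0$ and $\sum(k_i+1)\le k+1$. All derivatives of $p$ are bounded, so
\[
|\partial_x^{k+1}(\Phi(\ell)-\Phi(\ell^0))|\lesssim\dist(\ell,\ell^0)+\sum_{M\ne1}|M(z)| .
\]
Estimate one factor of $M(z)$ in $L^2$ and the others in $L^\infty$, and interpolate. This gives
\[
\|M(z)\|_2\lesssim\|z\|_{H^{-1/2}}^{d-\theta}\|z\|_{H^k}^\theta,\qquad \theta=\frac{\sum(k_i+1)-\frac12}{k+\frac12}\le1 .
\]
The right side is at most $\|z\|_{H^k}$. Since $k\le s<k+1$, the lemma follows.
\end{proof}

\section{Spectral properties around Gardner breathers}\label{S5}

We begin with a perturbation lemma on a half-line. By reflection it also applies to half-lines extending to $-\infty$.

\begin{lem}\label{half}
Let $M^{-1}\le|\gamma|\le M$, and let $A$ be a continuous traceless matrix on $[0,\infty)$ with $|A|\le M$. Let $\varphi_x=A\varphi$ with $M^{-1}\le e^{-\gamma x}|\varphi(x)|\le M$. If $E$ is continuous and $\|E\|_2$ is small in terms of $M$, then $\chi_x=(A+E)\chi$ has a nonzero solution with
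\[
\|\dist(\C\chi,\C\varphi)\|_{L^2\cap L^\infty}\lesssim_M\|E\|_2 .
\]
If $\gamma>0$, one can take $\chi(0)=\varphi(0)$. If $\gamma<0$, then $|\chi(x)|\lesssim_Me^{\gamma x/2}|\chi(0)|$.
\end{lem}

\begin{proof}
Let $e=\varphi/|\varphi|$ and $e^\perp=(-\bar e_2,\bar e_1)^T$, and write $\chi=\rho\,(e+\omega e^\perp)/|\varphi|$. Then $\rho=\varphi^*\chi$ and $\rho\omega=\det(\varphi,\chi)$. Using $e^*(A+A^*)e=(\log|\varphi|^2)_x$, the system becomes
\[
\frac{\rho_x}\rho=(\log|\varphi|^2)_x+\Gamma_1,\qquad (|\varphi|^2\omega)_x=|\varphi|^2\Gamma_2,
\]
where
\[
\Gamma_1=\omega\,e^*(A+A^*)e^\perp+e^*E(e+\omega e^\perp),\qquad \Gamma_2=\det\big(e,E(e+\omega e^\perp)\big)-\omega\Gamma_1 .
\]
For $|\omega|\le1$ we have $|\Gamma_2|\lesssim|E|+|\omega|^2$ and $|\Gamma_1|+|\partial_\omega\Gamma_2|\lesssim|E|+|\omega|$.

Integrate the equation for $\omega$ from $0$ if $\gamma>0$, and from $+\infty$ if $\gamma<0$. In both cases the kernel $|\varphi(y)|^2/|\varphi(x)|^2$ is $O(e^{-2|\gamma||x-y|})$ on the domain of integration, so it maps $L^2$ to $L^2\cap L^\infty$. The contraction principle gives a solution with $\|\omega\|_{L^2\cap L^\infty}\lesssim\|E\|_2$. The equation for $\rho$ then gives $|\chi(x)|\lesssim|\chi(0)|e^{\gamma x+C\|E\|_2\sqrt x}$.
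\end{proof}

Let $\ell$ be parallel for $q$, and let $f=(1+\partial_x)^{-1}q$. We say that $\ell$ is \emph{matched} with $c$ at time $t$ if, for each $j$, the lines $e^{-fJ}\ell_j$ and $\ell^c_j(t,\cdot)$ coincide at some point within distance $1$ of the center $X_j(t)$.

\begin{cor}\label{add}
Let $q\in H^\infty$ be small in $H^{-1/2}$, and let $\ell$ be parallel for $q$ and matched with $c$ at time $t$. Then
\[
\|(-1)^nq+\Phi(\ell)-Q_{\kk,c}(t)\|_{H^s}\lesssim\|q\|_{H^s}\qquad\text{for all }s\ge-\tfrac12 .
\]
\end{cor}

\begin{proof}
The line $\ell_j^c$ is spanned by a solution of $\varphi_x=U_0\varphi$ with $|\varphi|\approx e^{\re\ka_j|x-X_j|}$. Apply Lemma \ref{half} to \eqref{gauge}, with $p=0$, on each side of the matching point. Since $\dist(\ell,e^{-fJ}\ell)\lesssim|f|$, we get $\|\dist(\ell,\ell^c)\|_2\lesssim\|f\|_2\le\|q\|_{H^{-1/2}}$. Lemma \ref{Lip} completes the proof.
\end{proof}

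We now show that the eigenvalues $\la_j$, and the directions of their eigenfunctions, persist under rough perturbations.

\begin{prop}\label{eig}
Let $Q=Q_{\kk,c}(0)$, and let $v_0\in H^\infty$ with $\eta=\|v_0-Q\|_{H^{-1/2}}$ small. There are $\kk'\in\cK$ and a map $\tilde\ell$, parallel for $v_0$ with parameters $\kk'$, such that
\[
|\kk'-\kk|+\|\dist(\tilde\ell,\iota(\ell^{c'}))\|_2\lesssim\eta .
\]
Here $c_j'=c_je^{2(\ka_j-\ka_j')X_j(0)}$, and $\iota$, $\ell^{c'}$ are formed with $\kk'$ at $t=0$.
\end{prop}

\begin{proof}
Fix $j$ and translate so that $X_j(0)=0$. For $\la$ near $\la_j$, take $\ka$ near $\ka_j$ and set
\[
\varphi^\pm(x,\la)=e^{\pm\ka x}\,\cD(\la;\ell^c(0,x))\,e^\pm(\ka).
\]
These functions solve $\varphi_x=U[Q]\varphi$. On the half-line $\pm x\le0$, the kernel $\ell^c_j$ of $\cD(\la_j)$ stays a fixed distance from the line $\C e^\pm(\ka_j)$. By compactness of $\LL$,
\[
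|\varphi^\pm(x,\la)|\approx e^{-\re\ka\,|x|}\qquad\text{for }\pm x\le0,
\]
uniformly in $c$ and for $\la$ in a fixed disc around $\la_j$. The function
\[
\mathcal W_0(\la)=\det(\varphi^+,\varphi^-)=\det\cD(\la)\,\det(e^+,e^-)
\]
is holomorphic, does not depend on $c$, and has a simple zero at $\la_j$.

Apply Lemma \ref{half} to \eqref{gauge} with $p=Q$ and $z=v_0-Q$. We obtain solutions $\chi^\pm$ that decay on the half-lines $\pm x\le0$. Normalize them by $(\varphi^\pm)^*\chi^\pm=|\varphi^\pm|^2$ at $x=0$, so that $\chi^\pm(0)=\varphi^\pm(0)+O(\eta)$.

A decaying solution is unique up to a scalar, since Wronskians are constant. The decay is uniform in $\la$, so limits of decaying solutions decay. It follows that $\chi^\pm(0,\la)$ is continuous in $\la$, and real when $\la_j$ and $\la$ are real. Thus
\[
\mathcal W(\la)=\det(\chi^+,\chi^-)=\mathcal W_0(\la)+O(\eta)
\]
is continuous. It has a zero $\la_j'$ with $|\la'_j-\la_j|\lesssim\eta$. If $\la_j$ is real, the intermediate value theorem gives a real zero. Otherwise we use the winding number on a circle of radius $C\eta$, and put $\la'_{j^*}=\bar\la_j'$. This defines $\kk'$. At $\la_j'$ the system for $v_0$ has a solution decaying at both ends, and we let $\tilde\ell_j$ be its span.

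Let $Q'=Q_{\kk',c'}(0)$. By Lemma \ref{family}, $\|v_0-Q'\|_{H^{-1/2}}\lesssim\eta$. Repeat the construction with $Q'$ in place of $Q$, at $\la=\la_j'$. Now both $\varphi^\pm$ span $\iota(\ell^{c'})_j$. By uniqueness of decaying solutions, both $e^{fJ}\chi^\pm$ span $\tilde\ell_j$, where $f=(1+\partial_x)^{-1}(v_0-Q')$. The $L^2$ bound in Lemma \ref{half} and $\|f\|_2\lesssim\eta$ give the estimate.
\end{proof}

\section{Proof of the Main Theorem}\label{S6}

\begin{thm}[Stability for $s\ge-\frac12$]\label{stab}
Let $\mu\in\R$ and let $\kk$ be admissible. There are $\eta_0,C>0$ depending only on $\mu,\kk$, and constants $C_s$ depending only on $\mu,\kk,s$, such that the following holds. Let $B=B_{\kk,c}$, let
\[
\eta=\|w_0-B(0)\|_{H^{-1/2}}\le\eta_0,
\]
and let $w$ be the solution with data $w_0$ given by Theorem \ref{WP}. Then there is a symmetric $a\in C^1(\R;\C^n)$ with $a(0)=0$ and $\sup_t|a'(t)|\le C\eta$ such that
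\begin{equation}\label{final}
\sup_{t\in\R}\|w(t)-B_{\kk,ce^{a(t)}}(t)\|_{H^s}\le C_s\|w_0-B(0)\|_{H^s}
\end{equation}
for every $s\ge-\frac12$ with $w_0\in H^s$.
\end{thm}

\begin{rem}
For $B=B_{\al,\bt,\mu}(\cdot,\cdot\,;0,0)$, write $a_1=\bt x_2+i\al x_1$. The modulated solution in \eqref{final} is then $B_{\al,\bt,\mu}(t,\cdot\,;x_1(t),x_2(t))$, and $|x_1'|+|x_2'|\lesssim\eta$. So the case $s=2$ contains the main theorem of \cite{A2}.
\end{rem}

\begin{proof}
In Steps 1--4 we assume $w_0\in H^\infty$. Put $v=w/\sqrt2$, $v_0=v(0)$ and $\eta_s=\|w_0-B(0)\|_{H^s}\ge\eta$. In Steps 1--3 all Darboux transformations and all lines $\ell^c$ are formed with the parameters $\kk'$ of Proposition \ref{eig}.

\medskip
1. \emph{Removing the breather.} Let $Q'=Q_{\kk',c'}(0)$. By Lemma \ref{family}, $\|v_0-Q'\|_{H^s}\lesssim\eta_s$. Let $(q_0,\ell(0))$ be the Darboux transform of $(v_0,\tilde\ell)$. The transform of $(Q',\iota(\ell^{c'}))$ is $(0,\ell^{c'})$, so
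\[
q_0=(-1)^n(v_0-Q')+\Phi(\tilde\ell)-\Phi(\iota(\ell^{c'})).
\]
Proposition \ref{eig}, Lemma \ref{Lip} and the smoothness of $\iota$ give
\begin{equation}\label{removed}
\|q_0\|_{H^s}\lesssim\eta_s\quad(s\ge-\tfrac12),\qquad \|\dist(\ell(0),\ell^{c'})\|_2\lesssim\eta .
\end{equation}

\medskip
2. \emph{Evolution.} Let $q$ be the smooth solution with data $q_0$. By Proposition \ref{zero}, $\sup_t\|q(t)\|_{H^s}\lesssim\eta_s$. Extend $\ell(0)$ to a parallel map $\ell(t,x)$ by solving \eqref{Lax}. By Lemma \ref{Darboux}, $\tilde v=(-1)^nq+\Phi(\ell)$ is a $C^\infty$ solution of \eqref{G} with $\tilde v(0)=v_0$.

\medskip
3. \emph{Matching.} We construct symmetric vectors $c(t)$, with $\ell(t)$ matched with $c(t)$ at time $t$, such that
\begin{equation}\label{steps}
c(0)=c'e^{O(\eta)},\qquad c(t)=c(k)e^{O(\eta)}\quad\text{for }k\le t\le k+1,\ k=0,1,\dots
\end{equation}
Negative times are treated in the same way. We work with one index from each conjugate pair, and put $f=(1+\partial_x)^{-1}q$.

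By \eqref{removed}, there is a point within distance $\frac12$ of the center of $\ell_j^{c'}$ at which $e^{-fJ}\ell_j(0)$ is $O(\eta)$-close to $\ell_j^{c'}$. There $|\zeta_j|\approx1$. So we can make the two lines coincide by multiplying $c_j'$ by $e^{O(\eta)}$, which moves the center by $O(\eta)$. This defines $c(0)$.

Suppose that the lines are matched at a point $(k,X_*)$, and let $k<t\le k+1$. Let $X$ be the center of $\ell_j^{c(k)}$ at time $t$. Centers move with bounded speed, so $|X-X_*|\lesssim1$. Place the origin at $(k,X_*)$. The line $e^{-fJ}\ell_j$ is transported to $(t,X)$ by $T$, and $\ell_j^{c(k)}$ is transported by $T_0$. By Lemma \ref{transfer}(2), the two lines are $O(\eta)$-close at $(t,X)$. As before, multiplying $c_j(k)$ by $e^{O(\eta)}$ makes them coincide there. This proves \eqref{steps}. The matching is exact at each step, so the constants do not grow with $k$.

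Corollary \ref{add} now gives
\[
\sup_t\|\tilde v(t)-Q_{\kk',c(t)}(t)\|_{H^s}\lesssim\eta_s .
\]
In particular $\tilde v$ is bounded in $H^3$. The $L^2$ energy estimate for the difference of two solutions shows that $\tilde v=v$.

\medskip
4. \emph{Returning to $\kk$.} Let $X_j(t)$ now denote the center of $\ell_j^{c(t)}$ at time $t$, and put
\[
\hat c_j(t)=c_j(t)\exp\big(2(\ka_j'-\ka_j)X_j(t)-8(\ka_j'^3-\ka_j^3)t\big).
\]
By Lemma \ref{family}, $\|Q_{\kk',c(t)}(t)-Q_{\kk,\hat c(t)}(t)\|_{H^s}\lesssim\eta$. The center $X_j(t)$ varies by $O(1)$ on unit time intervals, so \eqref{steps} holds for $\hat c$, with $\hat c(0)=ce^{O(\eta)}$.

Thus $\hat c=ce^{\hat a}$, where $\hat a$ is symmetric, $\hat a(0)=O(\eta)$, and $\hat a$ varies by $O(\eta)$ on unit intervals. Interpolate smoothly the values $\hat a(k)-\hat a(0)$ at the integers. This gives a symmetric $a$ with $a(0)=0$ and $|a-\hat a|+|a'|+|a''|\lesssim\eta$. Lemma \ref{family} yields \eqref{final}.

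\medskip
5. \emph{Rough data.} Approximate $w_0-B(0)$ by its Fourier truncations, which does not increase any Sobolev norm. The solutions converge by Theorem \ref{WP}. The functions $a$ converge in $C^1_{loc}$ along a subsequence, by Arzel\`a--Ascoli. All the estimates pass to the limit.
\end{proof}

\begin{thm}[Norm inflation for $s<-\frac12$]\label{inst}
Let $s<-\frac12$, let $B$ be a multi-breather, and let $t_*,\ep>0$. There is a multi-breather $w$ with
\[
\|w(0)-B(0)\|_{H^s}<\ep,\qquad \|w(t_*)\|_{H^s}>\ep^{-1}.
\]
\end{thm}

\begin{proof}
Let $B=\sqrt2Q_{\kk,c}$ and write $Q=Q_{\kk,c}$. For large $L$, let $Q_L$ and $\tau_L$ be obtained by adding the parameters
\[
\ka_{n+1}=L,\quad \ka_{n+2}=2L,\qquad c_{n+1}=\frac{(-1)^n}L,\quad c_{n+2}=\frac{(-1)^n}{2L}.
\]
We will show that
\begin{equation}\label{gain}
\|Q_L(0)-Q(0)\|_{H^s}\to0,\qquad \liminf_{L\to\infty}\|Q_L(t_*)\|_{H^s}^2\ge\|Q(t_*)\|_{H^s}^2+\pi^2\|\boldsymbol\delta\|_{H^s}^2,
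\end{equation}
where $\boldsymbol\delta$ is the Dirac mass. Since $\sqrt2Q_L$ is again a multi-breather, finitely many repetitions prove the theorem.

Fix $t\in\{0,t_*\}$. The function $\tau$ is a sum of multiples of the exponentials $e^{\pm z_1\pm\dots\pm z_n}$. The two terms with all signs equal have nonzero coefficients, by Vandermonde's formula, and they dominate exponentially as $x\to\pm\infty$. Since $\tau\ne0$, the quotient of any term by $\tau$ is bounded and has its derivative in $L^2$.

Expand $\tau_L$ in its last two entries, using
\[
\Wr(p_1,\dots,p_n,e^{ax},e^{bx})=(b-a)(ab)^ne^{(a+b)x}\,\Wr\Big(\big(1-\tfrac{\partial_x}a\big)\big(1-\tfrac{\partial_x}b\big)p_j\Big)_{j\le n}
\]
with $a=\pm L$ and $b=\pm2L$. With $E_1=e^{2Lx-8L^3t}$ and $E_2=e^{4Lx-64L^3t}$, we obtain
\[
\tau_L=-L(2L^2)^ne^{-z_{n+1}-z_{n+2}}\,\tau\sum_{k=0}^3Z_k(1+r_k),\qquad (Z_0,\dots,Z_3)=(1,\,3iE_1,\,-3iE_2,\,E_1E_2),
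\]
where $\|r_k\|_\infty+\|\partial_xr_k\|_2=O(1/L)$. The sum $Z=\sum Z_k=1+E_1E_2+3i(E_1-E_2)$ satisfies $|Z|\gtrsim\sum|Z_k|$. Therefore
\[
Q_L=Q+2\partial_x\arg Z+2\partial_x\arg(1+r),\qquad r=\sum_kr_kZ_k/Z=O(1/L).
\]

At $t=0$, each $Z_k/Z$ is a fixed bounded function of $Lx$ with derivative in $L^2$. So $\|r_x\|_2=O(L^{-1/2})$. Also $\arg Z=g(Lx)$ for a fixed Schwartz function $g$, and $\|g(L\,\cdot)\|_{H^{s+1}}\to0$ because $s+1<\frac12$. This gives the first part of \eqref{gain}.

At $t=t_*$, the bounded function $\arg Z$ tends to $0$ locally uniformly, while $\arg Z(t_*,x+4L^2t_*)\to\frac\pi2\mathbf 1_{x>0}$ for $x\ne0$. Thus, in the sense of distributions,
\[
Q_L(t_*)\to Q(t_*),\qquad Q_L(t_*,\cdot+4L^2t_*)\to\pi\boldsymbol\delta .
\]
Test against $\phi_1+\phi_2(\cdot-4L^2t_*)$ with $\phi_1,\phi_2\in C_c^\infty$. The two summands are asymptotically orthogonal in $H^{-s}$, so duality gives the second part of \eqref{gain}.
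\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
For $s\ge-\frac12$, apply Theorem \ref{stab}. For $s<-\frac12$, apply Theorem \ref{inst}, noting that the orbit is bounded in $H^s$ by Lemma \ref{family}.
\end{proof}

\appendix

\section{Proof of Lemma \ref{high}}\label{AppA}

We adapt the formal inversion of Miura, Gardner and Kruskal \cite{MGK}, keeping track of the remainder. Let $q\in H^\infty$ with $\eta=\|q\|_{H^{N-1}}$ small. Put $\ep=1/\ka$, $\vt=\vt_\ka[q]$ and $v=\ka\vt$.

\medskip
1. \emph{Size of $v$.} Lemma \ref{angle} and \eqref{Pr} give $\ka\|\vt\|_2+\|\vt_x\|_2\lesssim\|q\|_2$, so $\|\vt\|_\infty\lesssim\eta$. Moser's estimate then gives $\|R_\ka\cN(\vt)\|_{H^N}\lesssim\eta\|\vt\|_{H^N}$. Hence $X=\|v\|_{H^N}$ satisfies
\begin{equation}\label{vsize}
X\approx\ka\|q\|_{N,\ka}\le\|q\|_{H^N},\qquad \|v\|_2+\ep X+\|\ep v\|_\infty\lesssim\eta .
\end{equation}

\medskip
2. \emph{Formal expansion.} By a \emph{term} we mean an expression $\ep^ah(\ep v)\prod_{i=1}^d\partial^{k_i}v$ with $a\ge0$ an integer and $h$ entire. Coefficients may be polynomials in $m$. Its \emph{weight} is $\sum(k_i+1)-a$. Equation \eqref{Pr} reads
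\[
q=\mathcal M(v):=\tfrac\ep2v_x+\ep^{-1}\sin\ep v-m(1-\cos\ep v),
\]
which is a sum of terms of weight at most $1$. The density $\rho=\ep^{-2}(1-\cos\ep v)$ is a term of weight $2$. Inverting $\mathcal M$ as a formal power series in $\ep$, we get $\rho=\sum_j\ep^j\rho_j(q)$. Here $\rho_j$ is a differential polynomial whose monomials have degree at least $2$ and weight at most $j+2$. In particular $\rho_0=\frac12q^2$ and $\rho_1=-\frac12qq_x$.

For $j<2N$, integration by parts replaces $\rho_j$ by a polynomial $\tilde\rho_j$ of the same kind that involves only derivatives of order at most $N-1$. Indeed, a monomial of degree at least $3$ carries at most $2N-2$ derivatives in total. So does a quadratic monomial, unless its number of derivatives is odd, in which case it is exact. We take $\tilde\rho_0=\rho_0$ and $\tilde\rho_1=0$. Define
\[
\cR=\ep^{-2N}\int\Big(\rho-\sum_{j<2N}\ep^j\tilde\rho_j(\mathcal M(v))\Big).
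\]
The integrand is a finite sum of terms of weight at most $2$, with $d\ge2$ and all $k_i\le N$. In each term $\sum k_i\le2N+1$, and $\sum k_i\le2$ if $N=1$. So at most two of the $k_i$ equal $N$.

Expand each $h(\ep v)$ by Taylor's formula to order $2N$, which preserves weights. The resulting terms with $a<2N$ make up the Taylor coefficients in $\ep$ of the integrand, of orders below $2N$. By construction these are exact derivatives. Thus $\cR$ is a finite sum of integrals of terms of weight at most $2N+2$, with at most two $k_i$ equal to $N$. Those with $d=2$ have constant $h$.

\medskip
3. \emph{Coercivity.} The terms with $d=2$ are determined by the linear relation $q=v+\frac\ep2v_x$. With $Y=\ep^2\xi^2/4$, they add up to
\[
\frac{\ep^{-2N}}2\int\Big(1-(1+Y)\sum_{k<N}(-Y)^k\Big)|\hat v|^2d\xi=\frac12\Big(-\frac14\Big)^N\|\partial^Nv\|_2^2 .
\]
In a term with $d\ge3$, put the two factors with the most derivatives in $L^2$ and the rest in $L^\infty$. The Gagliardo--Nirenberg inequality bounds its integral by $C\ep^a\|v\|_2^{d-\theta}X^\theta$, where $\theta\le d$ and
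\[
N\theta=\sum k_i+\frac{d-2}2\le2N+a+1-\frac d2\le2N+a .
\]
If $\theta\le2$, use $\|v\|_2\le X$. If $\theta>2$, use $\ep^aX^{\theta-2}\le(\ep X)^{\theta-2}$. In either case \eqref{vsize} gives the bound $C\eta^{d-2}X^2$. Therefore
\[
\mathcal E_{N,\ka}:=2\cA_\ka+2(-4)^N\ep^2\cR=\ep^2\big(\|v\|_2^2+\|\partial^Nv\|_2^2+O(\eta X^2)\big)\approx\|q\|_{N,\ka}^2 .
\]

\medskip
4. \emph{Conservation.} By definition,
\[
\ka^2\cA_\ka=\sum_{j<2N}\ep^j\int\rho_j(q)+\ep^{2N}\cR,
\]
and $|\cR|\lesssim\|q\|_{H^N}^2$ uniformly in $\ep$. The left side is conserved for every $\ep\in(0,1]$. Letting $\ep\to0$ shows successively that each $\int\rho_j(q)$ is conserved. Hence so are $\cR$ and $\mathcal E_{N,\ka}$. \qed

\section{Proof of Lemma \ref{Darboux}}\label{AppB}

\emph{Construction and item (1).} We look for $D(\la)=\la^nI+D_1\la^{n-1}+\dots+D_n$ with
\[
D(\la_j)\ell_j=0,\qquad D(-\la_j)J\ell_j=0\qquad(1\le j\le n).
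\]
For each row this is a square linear system, invariant under conjugation. Let $r(\la)$ be a real row polynomial of degree less than $n$ that solves the homogeneous system. The scalar polynomial $r(\la)r(-\la)^T$ has degree at most $2n-2$ and vanishes at the $2n$ points $\pm\la_j$. So it is zero. On the imaginary axis it equals $|r|^2$, whence $r=0$.

Thus $D$ exists, is unique and real, and depends smoothly on $(\kk,\ell)$. Clearly $\det D=\prod(\la^2-\la_j^2)$, so $D(\pm\la_j)$ has rank one. By uniqueness,
\begin{equation}\label{sym}
JD(-\la)J^{-1}=(-1)^nD(\la).
\end{equation}
Hence $D_k$ commutes with $J$ for even $k$ and anticommutes with it for odd $k$. In particular $D_1=d_1\sigma+d_2\sigma J$. We define
\[
\cD=\sigma^nD,\qquad \Phi=(-1)^n(m-2d_2)-m,\qquad \iota(\ell)_j=\operatorname{Ran}\cD(\la_j).
\]

\medskip
\emph{Item (2).} Here we regard $U$ and $V$ as functions of $u=m+q$. Conjugation by $J$ changes $\la$ to $-\la$ in both, so $J\ell_j$ is spanned by a solution at $-\la_j$. Hence $D_x+DU$ annihilates the kernel of $D$ at each $\pm\la_j$, and $\tilde U=(D_x+DU)D^{-1}$ has no poles. Expanding at infinity,
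\[
\tilde U=U+[D_1,\sigma]=\la\sigma+\tilde uJ,\qquad \tilde u=u-2d_2 .
\]

Likewise $\tilde V=(D_t+DV)D^{-1}$ is a traceless cubic polynomial with leading coefficient $-4\sigma$, and it is compatible with $\tilde U$. Let $Z$ be the difference between $\tilde V$ and the matrix $V$ associated with $\tilde u$. By \eqref{sym},
\[
Z=z_1\la\sigma+z_2\la\sigma J+(z_3\la^2+z_4)J .
\]
Moreover $Z_x-[\tilde U,Z]$ is a multiple of $J$ that does not depend on $\la$. Comparing coefficients gives $z_3=z_2=0$ and $z_4=\tilde uz_1$, that is, $Z=z_1\tilde U$.

For every potential, $\det V=-16\la^6+48m^2\la^4+O(\la^2)$. Since $\det\tilde V=\det V+O(\la^2)$, while adding $z_1\tilde U$ adds $8z_1\la^4+O(\la^2)$ to the determinant, we get $z_1=0$.

Conjugation by $\sigma$ changes the sign of the potential in $U$ and $V$. So $\cD$ intertwines the systems for $m+q$ and $(-1)^n\tilde u=m+\tilde q$. In the time-dependent case, compatibility shows that $\tilde q$ solves \eqref{G}. Finally, $\iota(\ell)_j$ is spanned by $\cD(\la_j)\chi$, where $\chi$ is any solution not lying in $\ell_j$. So $\iota(\ell)$ is parallel.

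\medskip
\emph{Item (3).} By \eqref{sym}, the monic polynomial $\sigma^n(\adj D)\sigma^n$ satisfies the conditions defining $D$ for the tuple $\iota(\ell)$. Therefore $\cD(\la;\iota(\ell))=(\adj D)\sigma^n$. Its range at $\la_j$ is $\ell_j$, and its product with $\cD(\la;\ell)$ is the scalar $\det D$, which does not depend on $x$. The second transformation thus returns $(q,\ell)$.

\medskip
\emph{Item (4).} Such an $\ell$ is constant and parallel for $q=0$, so $\tilde UD=DU_0$. At $\la=0$ this reads $(m-2d_2)JD(0)=mD(0)J$. Since $D(0)$ is invertible, \eqref{sym} gives $m-2d_2=(-1)^nm$.

\medskip
\emph{Item (5).} Use the coordinates $p=\psi_1+i\psi_2$ and $r=\psi_1-i\psi_2$, in which $J$ is diagonal and $\sigma$ exchanges $p$ and $r$. For $q=0$,
\[
\la r=(\partial_x+im)p,\qquad \la^2p=(\partial_x^2+m^2)p .
\]
By \eqref{sym}, the $p$-coordinate of $\cD\psi$ is a combination of $\la^kp$ with $k$ even and $\la^kr$ with $k$ odd. So it equals $\Lambda p$, where $\Lambda$ is a monic differential operator of order $n$ with smooth coefficients that do not depend on $\la$. The coefficient of $\partial_x^{n-1}$ is $d_1+id_2$ for even $n$, and $d_1+i(m-d_2)$ for odd $n$. In both cases it equals $d_1-i\Phi/2$.

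Take $\ell=\ell^c$. The $p$-coordinates of $e^+$ and $e^-$ have ratio $m+i\ka$. So the solution spanning $\ell_j^c$ has $p$-coordinate a nonzero multiple of the function $p_j$ of Definition \ref{defM}. Thus $\Lambda p_j=0$ for all $j$. The $p_j$ are linearly independent, so Abel's formula gives $\tau\neq0$ and $\tau_x/\tau=-d_1+i\Phi/2$. Hence $\Phi(\ell^c)=2\partial_x\arg\tau$. \qed

\end{document}
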